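\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\setlength{\parindent}{0in}
\parskip 7.2pt

\title[]{Exact sampling thresholds for low-rank matrix completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matrix completion asks for an unknown low-rank matrix given some of its
entries. We determine how many uniformly random entries are needed for a
generic $n\times n$ matrix of rank $r$ when computation is unrestricted. For
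the number of completions to be finite, one must see at least $2nr-r^2$
entries, and at least $r$ in every row and column. We prove that with high
probability it becomes finite at the very entry at which these two conditions
are first met. The rank may depend on $n$ in any way. For $r\ge 20\log n$ the
threshold is exactly $2nr-r^2$, and $\lceil\log n\rceil$ further entries make
the completion unique. Thus rank minimization needs no more random entries
than Gaussian measurements, up to an additive logarithm. The proof builds on
the dimension count used by Eldar, Needell and Plan in the Gaussian case.
\end{abstract}

\maketitle

\section{Introduction}

In low-rank matrix recovery, an unknown $M\in\mathbb{R}^{n\times n}$ of rank
$r$ is observed through a linear map $\mathcal A$ with values in
$\mathbb{R}^m$. If running time is no concern, the natural decoder is
\begin{equation}\label{eq:rank}
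\hat X=\argmin_X\ \rank(X)\quad\text{subject to}\quad
\mathcal A(X)=\mathcal A(M).
\end{equation}
The matrices of rank $r$ form a manifold of dimension
$$
D=D_r=2nr-r^2,
$$
so a typical $M$ cannot be recovered when $m<D$. Eldar, Needell and
Plan~\cite{ENP} proved that $D+1$ Gaussian measurements recover a fixed $M$
almost surely. They sort the matrices that might lie in the null space by
rank, and show that each class has too small a dimension to satisfy all the
random constraints.

\subsection{Low-Rank Matrix Completion}

In matrix completion the measurements are entries of $M$, at positions chosen
uniformly at random. These have a discrete distribution and vanish on many
low-rank matrices, so the theorem of~\cite{ENP} does not apply. Nuclear-norm
minimization recovers an incoherent matrix from $nr\,\mathrm{polylog}(n)$
entries~\cite{CT,Gross}, and recently $O(nr\log n)$ entries were shown to
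suffice~\cite{Hariri,Yan}. The logarithm is needed for the worst incoherent
matrices~\cite{CT}.

For a \emph{generic} matrix, completability depends only on the observed
positions. Singer and Cucuringu~\cite{SC} and Kir\'aly, Theran and
Tomioka~\cite{KTT} developed this point of view and raised the question of the
threshold for random positions. For fixed $r$, Hamaguchi and
Tanigawa~\cite{HT} showed that $n\log n+O(n\log\log n)$ entries suffice, also
for tensors. Pimentel-Alarc\'on, Boston and Nowak~\cite{PBN} allow $r$ to grow
and use $O(r+\log n)$ entries per column, but require at least $r(n-r)$
columns. When $r$ is proportional to $n$, the problem can be phrased as erasure
decoding of a product code~\cite{BDGGZ}. Symmetry arguments for such
codes~\cite{KCP} locate the recovery of most entries to within $o(n^2)$
samples.

The closest results concern the parallel problem of rigidity of a random graph
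in $\mathbb{R}^d$. For fixed $d$, Lew, Nevo, Peled and Raz~\cite{LNPR} proved
that rigidity appears together with minimum degree $d$. Krivelevich, Lew and
Michaeli~\cite{KLM} conjectured that for $d\gg\log n$ the count of degrees of
freedom gives the threshold up to a factor $1+o(1)$. Peled and
Peleg~\cite{PP} confirmed this for $d=o(\sqrt n)$.

How many random entries does a generic matrix of arbitrary rank need? We answer
this with no error term for recovery up to finitely many candidates. For
unique recovery and $r\ge20\log n$, we answer it to within
$\lceil\log n\rceil$ entries. To our knowledge no result of this precision was
known for growing rank.

\section{Uniqueness Results}\label{sec:results}

Let $e_1,\dots,e_{n^2}$ be the positions of $[n]^2$ in uniformly random order,
and put $E_m=\{e_1,\dots,e_m\}$. A \emph{completion} of $M$ from
$E\subset[n]^2$ is a complex matrix of rank at most $r$ that agrees with $M$
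on $E$. A statement holds for \emph{generic} $M$ if it holds outside a proper
algebraic subset of the matrices of rank $r$. It then holds almost surely for
$M=UV^T$ with Gaussian $n\times r$ factors. \emph{With high probability}
(w.h.p.) means with probability tending to $1$ as $n\to\infty$. Logarithms are
natural.

Call a row or a column a \emph{line}. A line with fewer than $r$ observed
entries can be moved without changing the data or the rank. So there are
infinitely many completions at all times before
$$
\tau_r=\min\{m\ge D_r:\ \text{every line contains at least $r$ elements of }
E_m\}.
$$
Our first theorem says that there is no further obstruction.

\begin{theorem}[Finite Recovery]\label{thm:finite}
Let $r=r(n)$ satisfy $1\le r<n$. With high probability, a generic matrix of
rank $r$ has finitely many completions from $E_{\tau_r}$. If $r\ge20\log n$,
then w.h.p.\ $\tau_r=2nr-r^2$.
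\end{theorem}

If $M$ is its own only completion, then~\eqref{eq:rank} returns $M$. This
happens very soon afterwards.

\begin{theorem}[Unique Recovery]\label{thm:unique}
Let $r=r(n)$ satisfy $1\le r<n$. In each of the following cases, w.h.p.\ a
generic matrix of rank $r$ has exactly one completion from $E_m$:
\begin{enumerate}
\item[(a)] $m=\tau_{r+1}$;
\item[(b)] $r\ge20\log n$ and $m\ge 2nr-r^2+\log n$;
\item[(c)] $r\ge4n/5$, $n-r\to\infty$ and $m\ge2nr-r^2+1$.
\end{enumerate}
\end{theorem}

\begin{remarks}
{\bfseries 1.} These are weak recovery statements in the sense of~\cite{ENP}.
Recovery of \emph{all} matrices of rank at most $r$ fails as soon as one entry
is unobserved, since a matrix with one nonzero entry has rank one.

{\bfseries 2.} As the sequence $r(n)$ is arbitrary, the failure probabilities
in Theorem~\ref{thm:finite} and in (a) and (b) tend to zero uniformly in $r$.
\end{remarks}

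The proofs occupy Section~\ref{sec:proofs}. Section~\ref{sec:discussion}
compares the bounds with those for other measurements and lists what remains
open.

\section{General Results and Proofs}\label{sec:proofs}

Both theorems come from a general result on the set of entries that the data
determine to first order. We begin with the standard linearization
\cite{SC,KTT}.

Put $k=n-r$, so that $D=n^2-k^2$. Let $M=UV^T$ be generic, and let $P,Q$ be
$k\times n$ matrices whose rows span the null spaces of $U^T$ and $V^T$. We
may take $P,Q$ generic. The complex tangent space at $M$ to the matrices of
rank $r$ is
$$
T=\{XV^T+UY^T\}=\{F\in\C^{n\times n}:PFQ^T=0\}.
$$
For $E\subset[n]^2$ define
\begin{gather*}
\N_r(E)=\{F\in T:F|_E=0\},\qquad \rk_r(E)=D_r-\dim\N_r(E),\\
\cl_r(E)=\{e:F_e=0\text{ for all }F\in\N_r(E)\}.
\end{gather*}
The last two are the rank function and closure of a matroid that does not
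depend on the generic $M$. We say that $E$ \emph{spans in rank $r$} if
$\N_r(E)=0$. This holds exactly when a generic $M$ has finitely many
completions from $E$. Appending generic columns to $U$ and $V$ gives
$\N_r(E)\subset\N_{r+1}(E)$. Hence $\cl_{r+1}(E)\subset\cl_r(E)$, and a set
that spans in some rank spans in all lower ranks.

A \emph{stress} on $E$ is a matrix $\omega$ supported on $E$ that annihilates
$T$ under the pairing $\langle\omega,F\rangle=\sum_e\omega_eF_e$.
Equivalently, $U^T\omega=0$ and $\omega V=0$. The stresses on $E$ form a space
$\Omega(E)$ of dimension $|E|-\rk_r(E)$. An element $e\in E$ lies in
$\cl_r(E\setminus\{e\})$ if and only if $\omega_e\neq0$ for some
$\omega\in\Omega(E)$.

We often view $E$ as a bipartite graph whose vertices are the lines. Any $r$
rows of $U$, or of $V$, are independent, which gives three facts. In them
$A$ is a set of rows, $B$ is a set of columns, and $|A|,|B|\ge r$.
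\begin{enumerate}
\item[(F1)] Every nonzero line of a stress has at least $r+1$ nonzero entries.
\item[(F2)] If $E\cap(A\times B)$ spans in rank $r$ as a pattern for
$A\times B$ matrices, then $A\times B\subset\cl_r(E)$.
\item[(F3)] If $A\times B\subset\cl_r(E)$ and $E$ has $r$ elements in
$\{i\}\times B$, then $\{i\}\times B\subset\cl_r(E)$. The same holds for
columns.
\end{enumerate}
For (F2), note that $T$ restricts to the tangent space of the submatrix. For
(F3), write row $i$ of $U$ as $\sum_{a\in A}c_aU_a$. If $F\in\N_r(E)$, then
the row vector $F_i-\sum_ac_aF_a$ has the form $x^TV^T$ and agrees with $F_i$
on $B$. It has $r$ zeros, so $x=0$.

Our general result says that a closure containing $E_D$ cannot have
intermediate size. Call $H\subset[n]^2$ \emph{admissible} if
$|E_D\setminus H|\le2$.

\begin{theorem}\label{thm:gap}
Suppose that $r\to\infty$ and $k/n\to\kappa\in(0,1]$, and fix $\eps>0$. With
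high probability, every admissible $H$ with $|H|\ge D+\eps n^2$ satisfies
$$
|\cl_{r+1}(H)|\ge(1-\eps)n^2 .
$$
\end{theorem}

\begin{remarks}
{\bfseries 1.} The additional elements of $H$ may be chosen by an adversary
who sees $E_D$. This lets us take $H=\cl_r(E_D)$.

{\bfseries 2.} The rank $r+1$ and the two exceptional elements are needed only
for Theorem~\ref{thm:unique}.
\end{remarks}

The first tool is the argument of~\cite{ENP} in algebraic form. The entries
are not generic measurements, but the equations $PFQ^T=0$ can serve as such.

\begin{lemma}\label{lem:count}
Let $\mathcal Z$ be a constructible set of complex $n\times n$ matrices of
rank $\rho\ge1$, closed under multiplication by nonzero scalars. If
$\dim\mathcal Z\le t\min(\rho/2,t)$, then for generic $t\times n$ matrices
$P,Q$ no $F\in\mathcal Z$ satisfies $PFQ^T=0$.
\end{lemma}

\begin{proof}
Fix $F\in\mathcal Z$ and $0\le j\le\min(\rho,t)$. The matrices $Q$ with
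$\rank(FQ^T)=j$ have codimension $(\rho-j)(t-j)$. For each of them, $PFQ^T=0$
imposes $tj$ conditions on $P$. The total is
$$
(\rho-j)(t-j)+tj=\rho t-j(\rho-j).
$$
If $\rho\le2t$, the right side is at least $\rho t-\rho^2/4\ge\rho t/2$. If
$\rho\ge2t$, the left side is at least $t(t-j)+tj=t^2$. So the set of triples
$(F,P,Q)$ with $F\in\mathcal Z$ and $PFQ^T=0$ has dimension at most $2nt$. By
scaling $F$, its nonempty fibers over $(P,Q)$ have dimension at least one. Its
image therefore has dimension less than $2nt$.
\end{proof}

\begin{lemma}\label{lem:two}
\emph{(a)} If $E$ misses at most $k^2$ positions in all, and at most $k/4$ in
each line, then $E$ spans in rank $r$.

\emph{(b)} Let $t\le k$ and $1\le\rho\le2t$. If
$\dim\N_{r+t}(E)\le t\rho/2$, then every matrix in $\N_r(E)$ has rank less
than $\rho$.
\end{lemma}

\begin{proof}
(a) A matrix of rank $\rho$ is determined by the $\rho$ rows and $\rho$
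columns through an invertible minor. So the matrices of rank $\rho$ that
vanish on $E$ form a set of dimension at most $\min(\rho k/2,k^2)$. Apply
Lemma~\ref{lem:count} with $t=k$ for each $\rho$.

(b) Use the first $k-t$ rows of $P,Q$ to define $\N_{r+t}(E)$, and let $P',Q'$
consist of the other $t$ rows. Each $F\in\N_r(E)$ lies in $\N_{r+t}(E)$ and
satisfies $P'FQ'^T=0$. Apply Lemma~\ref{lem:count} to $P',Q'$ and the matrices
of rank $\rho'$ in $\N_{r+t}(E)$, for each $\rho'\ge\rho$.
\end{proof}

To bound $\dim\N_r(E)$ we cut the pattern into pieces, in the spirit of the
rigid partitions of~\cite{KLM}. We use the tensor description
from~\cite{BDGGZ}. For a set $S$ of positions and generic vectors
$p_i\in\C^a$, $q_j\in\C^b$, let
$$
\nu_{a,b}(S)=|S|-\dim\operatorname{span}\{p_i\otimes q_j:(i,j)\in S\}.
$$
Then $\dim\N_r(E)=\nu_{k,k}(E^c)$. The number $\nu_{a,b}(S)$ is nonincreasing
in $a$ and $b$, and deleting an element of $S$ lowers it by at most one. If
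the rows are partitioned into sets $A_\alpha$, and $S_\alpha$ is the part of
$S$ in the rows $A_\alpha$, then
\begin{equation}\label{eq:split}
\nu_{a,b}(S)\le\sum_\alpha\nu_{a_\alpha,b}(S_\alpha)
\qquad\text{whenever }\sum_\alpha a_\alpha\le a .
\end{equation}
Indeed, we may place the vectors $p_i$, $i\in A_\alpha$, in independent
subspaces of dimensions $a_\alpha$, and specializing cannot increase the
dimension of the span. The same holds for columns. Each $S_\alpha$ may then be
cut by its own partition of the columns.

Recall that $S$ is \emph{$\eta$-regular} on $A\times B$ if its density on
every $A'\times B'$ with $|A'|\ge\eta|A|$ and $|B'|\ge\eta|B|$ is within
$\eta$ of its density on $A\times B$. We use Szemer\'edi's regularity lemma
in its bipartite form (see~\cite{KS}). For every $\eta>0$ there is $L_0$ such
that, for large $n$ and any $S\subset[n]^2$, there are $L\le L_0$, disjoint
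row sets $A_1,\dots,A_L$ and disjoint column sets $B_1,\dots,B_L$, all of size
$\lfloor n/L\rfloor$, with $S$ being $\eta$-regular on all but $\eta L^2$ of
the blocks $A_\alpha\times B_\beta$.

\begin{lemma}\label{lem:regular}
For every $\eta>0$ there is $\eta'\in(0,\eta)$ such that the following holds
for large $N$. Let $S$ be $\eta'$-regular of density $w$ on an $N\times N$
block, and let $x,y\in(0,1]$ satisfy $w\le xy$. Then
$$
\nu_{\lfloor(x+\eta)N\rfloor,\lfloor yN\rfloor}(S)\le\eta N^2 .
$$
\end{lemma}

\begin{proof}
Fix $s$ with $e^{-2\eta^2s}\le\eta/2$. Given a group $I$ of $s$ rows, the
\emph{type} of column $j$ is $\{i\in I:(i,j)\in S\}$. Let $R\subset I$ contain
each row independently with probability $x$, and let $J\subset R$ retain each
row independently with probability $w/x\le y$. Call $I$ \emph{good} if, for
each $J_0\subset I$, the number of columns of type $J_0$ is within $s\eta'N$
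of $N\,\PP(J=J_0)$.

A random group is good with probability at least $1-2^{s+2}\eta'$. To see
this, reveal its rows one at a time. By regularity, all but $2\eta'N$ rows
split a given set of columns in the proportions $w$ and $1-w$, up to an error
of $\eta'N$ columns. Apply this to each current type class. It follows that,
after discarding at most $s+2^{s+2}\eta'N$ rows, we can partition the rest
into good groups.

Fix a good group $I$. For each pair $J_0\subset R_0\subset I$ in turn, put
$\lfloor N\,\PP(J=J_0,R=R_0)\rfloor$ unused columns of type $J_0$, or as many
as remain, into a class $B_{R_0}$. At most $2^ss\eta'N+3^s$ columns are left
over. Discard their entries in $I$, and also those of the classes with
$|R_0|>a':=\lfloor(x+\eta)s\rfloor$. By Hoeffding's inequality these classes
contain at most $\eta N/2$ columns.

In a remaining block $I\times B_{R_0}$, the elements of $S$ lie in at most
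$a'$ rows, and each row has at most $b_{R_0}=\lfloor yN\,\PP(R=R_0)\rfloor$ of
them. The corresponding tensors in $\C^{a'}\otimes\C^{b_{R_0}}$ are therefore
independent. Since $\sum_{R_0}b_{R_0}\le yN$, we can apply~\eqref{eq:split}
to the classes and then to the groups. This bounds the quantity in the lemma
by the number of discarded entries, which is at most $\eta N^2$ for small
$\eta'$ and large $N$.
\end{proof}

For $r=o(n)$ we need a different statement, with a poor constant but no error
term.

\begin{lemma}\label{lem:square}
For every $\eta\in(0,1)$ there is $\gamma>0$ such that the following holds for
large $n$. If $|H|\ge\eta n^2$, there is a square $A\times B$ of side at least
$\gamma n$ on which $H$ has at least $\gamma n^2$ elements and spans in every
rank up to $\gamma n$.
\end{lemma}

\begin{proof}
Let $\beta(A,B)$ be the minimum, over $a\in A$ and $b\in B$, of the fraction
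of pairs $(i,j)\in A\times B$ with $(a,j),(i,j),(i,b)\in H$. The regularity
lemma gives an $(\eta/100)$-regular block of density $w\ge\eta/2$ whose side
$N_0$ is at least a constant times $n$. Delete its lines with fewer than
$(w-\eta/100)N_0$ elements of $H$. There are at most $\eta N_0/100$ of them on
each side. Every remaining line has at least $\eta N_0/4$ remaining neighbors,
so by regularity the remaining rectangle has $\beta\ge\beta_0:=(\eta/4)^3$.

Suppose we choose $N$ rows and $N$ columns at random from a rectangle with
sides between $N$ and $4N$. Apply Hoeffding's inequality to the rows and then
to the columns, and take a union bound over $(a,b)$. The probability that
$\beta$ drops by more than $N^{-1/3}$ is at most $32N^2\exp(-N^{1/3}/2)$. Fix
$n_0$ so that this is less than $1/4$ for $N\ge n_0$, and so that
$\sum_{j\ge0}(2^jn_0)^{-1/3}<\beta_0$.

First pass to a square $A\times B$ of side $N=2^ln_0\in(N_0/4,N_0/2]$. Then
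repeatedly cut each square into four by halving its rows and columns at
random. At every cut, with positive probability all four pieces lose no more
than the amount above. We end with squares of side $n_0$ and $\beta>0$, on
each of which $H$ is a connected graph.

A connected graph spans in rank one. Indeed, if $x_iv_j+u_iy_j=0$ on its
edges, then all the ratios $x_i/u_i$ and $-y_j/v_j$ are equal. Thus
$\nu_{n_0-1,n_0-1}(H^c)=0$ on each final square. Undoing the cuts
with~\eqref{eq:split} gives $\nu_{N-2^l,N-2^l}(H^c)=0$ on $A\times B$. So $H$
spans there in rank $2^l=N/n_0$. In particular it has at least $N^2/n_0$
elements there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume $\eps<1$. Write $r'=r+1$.

\emph{Case 1: $\kappa<1$.} We use two properties of $E_D$. First, by
Hoeffding's inequality and a union bound, w.h.p.
\begin{equation}\label{eq:disc}
|(A\times B)\setminus E_D|\le\kappa^2|A||B|+o(n^2)
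\quad\text{uniformly in }A,B.
\end{equation}
Second, there is $\zeta>0$ such that w.h.p.
\begin{equation}\label{eq:pattern}
\begin{gathered}
\text{every matrix of rank at most $\zeta n$ that vanishes on an}\\
\text{admissible set has at most $\eps n^2$ nonzero entries.}
\end{gathered}
\end{equation}
Indeed, by~\cite{RBG}, a list of $h$ polynomials of degree at most $d$ in $v$
variables has at most $\binom{hd+v}{v}$ zero patterns. Take $h=n^2$, $d=2$ and
$v=2n\lfloor\zeta n\rfloor$. The matrices of rank at most $\zeta n$ then have
at most $e^{c(\zeta)n^2}$ supports, where $c(\zeta)\to0$ as $\zeta\to0$. Since
$D$ is of order $n^2$, a fixed set of more than $\eps n^2$ positions meets
$E_D$ at most twice with probability at most $e^{-c'n^2}$, where
$c'=c'(\eps,\kappa)>0$. A union bound proves~\eqref{eq:pattern}.

Put $\delta=\kappa(1-\kappa)\eps/8$, and decrease $\zeta$ so that
$\zeta\le\delta$. Let $\eta>0$ be small in terms of $\kappa,\delta,\zeta$, and
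put $\lambda=\kappa+\eta<1$. Given $H$ as in the theorem, apply the regularity
lemma to $S=H^c$ with the parameter $\eta'$ of Lemma~\ref{lem:regular}. For
large $n$, the densities $w_{\alpha\beta}$ of $S$ on the blocks are at most
$\lambda^2$ by~\eqref{eq:disc}. Their average is at most $\lambda^2-\eps$,
because $|S|\le k^2-\eps n^2$. Define
$$
\theta_{\alpha\beta}=\lambda+(1-\lambda)w_{\alpha\beta}/\lambda^2
\in[\lambda,1].
$$
Let $\theta_\alpha$ be the average of these numbers over $\beta$, and let
$\theta\le1-(1-\lambda)\eps$ be their overall average. Set
$$
x_\alpha=\frac{\lambda\theta_\alpha}{\sqrt\theta},\qquad
y_{\alpha\beta}=\frac{\lambda\sqrt\theta\,\theta_{\alpha\beta}}{\theta_\alpha}.
$$
These lie in $(0,1]$, and
$x_\alpha y_{\alpha\beta}=\lambda^2\theta_{\alpha\beta}\ge w_{\alpha\beta}$.
The average of $x_\alpha$ is $\lambda\sqrt\theta$, and so is the average of
$y_{\alpha\beta}$ over $\beta$ for each $\alpha$. For small $\eta$,
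$$
\lambda\sqrt\theta+\eta\le\lambda-\lambda(1-\lambda)\eps/2+\eta
\le\kappa-2\delta .
$$
Discard the entries outside the regular blocks. Apply~\eqref{eq:split} to the
rows, then to the columns within each $A_\alpha$, and use
Lemma~\ref{lem:regular} on every regular block. With
$t=\lfloor\delta n\rfloor$ we obtain
$$
\dim\N_{r'+t}(H)=\nu_{k-1-t,\,k-1-t}(S)\le3\eta n^2
\le t\lfloor\zeta n\rfloor/2 .
$$
By Lemma~\ref{lem:two}(b), all matrices in $\N_{r'}(H)$ have rank less than
$\zeta n$. The support of a generic element of this space is the complement of
$\cl_{r'}(H)$. So~\eqref{eq:pattern} finishes this case.

\emph{Case 2: $\kappa=1$.} Now $r=o(n)$, and $D$ and $D_{r'}$ are both
$(2+o(1))rn$. Fix $\eta>0$ small in terms of $\eps$. We may replace $H$ by
$\cl_{r'}(H)$. Apply Lemma~\ref{lem:square} and (F2) repeatedly to the part of
$H$ not yet covered. This gives a union $S\subset H$ of at most $K=K(\eta)$
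squares, each of side at least $r'$, with $|H\setminus S|\le\eta n^2$. Put
$\sigma=|S|/n^2\ge\eps-\eta$.

We first bound the rank of $S$. Mark $r'$ rows and $r'$ columns in each
square. For every unmarked line that meets $S$, choose $r'$ elements of $S$
where it crosses marked lines. By (F1) the chosen set carries no nonzero
stress in rank $r'$. At least $2\sqrt\sigma\,n$ lines meet $S$, so
\begin{equation}\label{eq:rankS}
\rk_{r'}(S)\ge r'(2\sqrt\sigma\,n-2Kr')\ge(\sqrt\sigma-o(1))D .
\end{equation}

Next we follow the growth of the closure, as in~\cite{LNPR,PP}. Fix any union
$S$ of at most $K$ squares, of density $\sigma$, and at most two indices to be
skipped. Add the other elements among $e_1,\dots,e_D$ to $S$ in order. Call a
step \emph{wasted} if the current closure in rank $r'$ has at most
$(\sigma+\eta)n^2$ elements and contains the new position. Given the past,
this has probability at most $\sigma+\eta+o(1)$. By Azuma's inequality, more
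than $(\sigma+2\eta)D$ steps are wasted with probability at most
$e^{-c(\eta)D}$. There are $e^{O(n)}$ choices of $S$ and of the skipped
indices, while $D/n\to\infty$. So w.h.p.\ this occurs for none of them.

Return to the set $S$ obtained from $H$, and skip the elements of
$E_D\setminus H$. All the closures lie in $H$, so every step that is not
wasted raises the rank. Hence
$$
D_{r'}\ge\rk_{r'}(S)+(1-\sigma-2\eta)D-2 .
$$
With~\eqref{eq:rankS} this gives $\sqrt\sigma\,(1-\sqrt\sigma)\le3\eta$ for
large $n$. Since $\sigma\ge\eps-\eta$ and $\eta$ is small, we get
$\sigma\ge1-\eps$.
\end{proof}

We now pass from almost all entries to all of them. This is where the degree
condition in $\tau_r$ is used.

\begin{lemma}\label{lem:finish}
Suppose that $k/n\to\kappa>0$. There is $\eps_0>0$ such that w.h.p.:
\begin{enumerate}
\item[(a)] if $|\cl_r(E_{\tau_r})|\ge(1-\eps_0)n^2$, then $E_{\tau_r}$ spans
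in rank $r$;
\item[(b)] if $r\ge20\log n$, then $\tau_r=D$, and every admissible $H$ with
$|\cl_{r+1}(H)|\ge(1-\eps_0)n^2$ spans in rank $r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(H,r')$ be $(E_{\tau_r},r)$ in (a) and $(H,r+1)$ in (b). Let $\xi>0$ be a
small constant, chosen below. Delete $\lfloor5\eps_0n^2/k\rfloor$ rows and
equally many columns, including all lines in which $\cl_{r'}(H)$ misses more
than $k/5$ positions. For small $\eps_0$, the remaining square has side at
least $\max(r'+4k/5,(1-\xi)n)$, and Lemma~\ref{lem:two}(a) applies to
$\cl_{r'}(H)$ on it. By (F2) the square lies in $\cl_{r'}(H)$.

Extend it to a maximal rectangle in $\cl_{r'}(H)$, and let $\mathcal L$ be the
set of lines outside that rectangle. Then $|\mathcal L|\le2\xi n$. By (F3),
each line of $\mathcal L$ has fewer than $r'$ neighbors outside $\mathcal L$
in the graph $H$. We must show that $\mathcal L$ is empty.

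We use one estimate twice. Suppose a random graph contains any $j$ given
positions with probability at most $p^j$, where $np\le K\ell$, $K$ is constant
and $\ell\to\infty$. The probability that some set of $z$ lines,
$1\le z\le2\xi n$, induces at least $\ell z/4$ edges is at most
\begin{equation}\label{eq:small}
\sum_{1\le z\le2\xi n}
\Big[\frac{2en}{z}\Big(\frac{4eKz}{n}\Big)^{\ell/4}\Big]^z=o(1),
\end{equation}
provided $\xi\le1/(16eK)$.

Suppose first that $r\ge20\log n$. The mean degree in $E_D$ is
$(1+\kappa+o(1))r$. By Chernoff's bound, w.h.p.\ all degrees are at least
$(1+\kappa/2)r$. (For $\kappa=1$ a given line fails with probability at most
$e^{-(1+o(1))r/16}$, and for $\kappa<1$ the rank is of order $n$.) Thus
$\tau_r=D$, and in $E_D$ each line of $\mathcal L$ has at least
$\ell=\kappa r/3$ neighbors in $\mathcal L$. By~\eqref{eq:small} with
$p=2r/n$, the set $\mathcal L$ is empty.

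Now let $r<20\log n$, so that only (a) is at issue. Generate the random order
from independent uniform labels in $[0,1]$, and let $G(p)$ be the set of
positions with label at most $p$. Put $p_1=200(\log n)/n$, and define
$p_0\le p_1$ by
$$
\PP(\mathrm{Bin}(n,p_0)<r)=(\log n)/n .
$$
The rows are independent, so w.h.p.\ some row has degree less than $r$ in
$G(p_0)$. Together with Chernoff's bound this gives
$G(p_0)\subset E_{\tau_r}\subset G(p_1)$ w.h.p.

Let $\ell=\lfloor c\log n\rfloor$, and call a line \emph{light} if its degree
in $G(p_0)$ is less than $r+\ell$. The ratio of the binomial probabilities at
$j+1$ and $j$ is at most $2np_1/(j+1)$. So for a small absolute constant
$c>0$, a line is light with probability at most
$$
\frac{\log n}{n}\sum_{i=0}^{\ell}\frac{(2np_1)^i}{i!}
\le\frac{\log n}{n}\Big(\frac{2enp_1}{\ell}\Big)^{\ell}\le n^{-0.9}.
$$
Ignoring one position in the line increases this probability by a factor of at
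most $1/(1-p_0)$. The expected number of pairs of light lines at distance at
most two in $G(p_1)$ is therefore $O((n^2p_1+n^3p_1^2)n^{-1.8})=o(1)$. Assume
there is no such pair.

In $E_{\tau_r}$, every line of $\mathcal L$ has a neighbor in $\mathcal L$,
and it has at least $\ell$ such neighbors if it is not light. The neighbors of
distinct light lines are distinct and not light. So at most half of
$\mathcal L$ is light, and $\mathcal L$ induces at least
$\ell|\mathcal L|/4$ edges. By~\eqref{eq:small} with $p=p_1$, it is empty.
\end{proof}

We can now prove the first main theorem. The exact count comes from symmetry.
If $E_D$ carries a nonzero stress, then a constant fraction of its elements
are redundant. Theorem~\ref{thm:gap} shows that the last element is rarely
redundant, unless the closure is already almost everything.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
It suffices to prove the result along a subsequence of any given subsequence.
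So assume that $k/n\to\kappa$, and that each of $r$ and $k$ is either constant
or tends to infinity.

\emph{Case 1: $\kappa=0$.} If $k$ is constant, then w.h.p.\ no two of the
$k^2$ positions outside $E_D$ share a line. Their tensors $p_i\otimes q_j$ are
then $k^2$ unrelated generic tensors of rank one, and form a basis of
$\C^k\otimes\C^k$. If $k\to\infty$, the probability that some line misses more
than $k/5$ positions is at most $2n(5ek/n)^{k/5}=o(1)$, and
Lemma~\ref{lem:two}(a) applies. Either way $E_D$ spans w.h.p., which also
forces $\tau_r=D$.

In the other two cases, let $\eps_0$ be as in Lemma~\ref{lem:finish}. That
lemma gives the claim about $\tau_r$.

\emph{Case 2: $r$ is constant.} While $\cl_r(E_m)$ misses at least
$\eps_0n^2$ positions, each step raises the rank with probability at least
$\eps_0$. The rank never exceeds $D=O(n)$. So w.h.p.\ the closure misses fewer
than $\eps_0n^2$ positions at time $\lfloor\frac12n\log n\rfloor$. At that
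time w.h.p.\ some line is still empty, so $\tau_r$ comes later. Apply
Lemma~\ref{lem:finish}(a).

\emph{Case 3: $r\to\infty$ and $\kappa>0$.} Let $c=10^{-4}$. Since
$D/n^2\le2r/n$ and $r\ge2$, the probability that some square of side
$a\le cn$ contains $(r+1)a$ elements of $E_D$ is at most
$$
\sum_{1\le a\le cn}
\Big[\Big(\frac{en}{a}\Big)^2\Big(\frac{2ea}{n}\Big)^{r+1}\Big]^a
\le\sum_{1\le a\le cn}\Big(\frac{8e^5a}{n}\Big)^a=o(1).
$$
By (F1), w.h.p.\ every nonzero stress on $E_D$ thus has more than $cn$ nonzero
rows or more than $cn$ nonzero columns. It then has at least $crn\ge cD/2$
nonzero entries.

Fix $\eps\in(0,\eps_0)$, and let
$$
W=\{e\in E_D:\ e\in\cl_r(E_D\setminus\{e\}),\
|\cl_r(E_D\setminus\{e\})|<D+\eps n^2\}.
$$
Given $E_{D-1}$, the position $e_D$ is uniform among the other $k^2+1$
positions. Hence, by exchangeability,
\begin{equation}\label{eq:W}
\mathbb E|W|=D\,\PP(e_D\in W)\le D\,\frac{\eps n^2+1}{k^2+1}.
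\end{equation}

Assume the bound on stresses and the conclusions of Theorem~\ref{thm:gap} and
Lemma~\ref{lem:finish}, and suppose that $E_{\tau_r}$ does not span. Then
$H=\cl_r(E_D)$ has fewer than $D+\eps n^2$ elements. Otherwise
$\cl_r(E_{\tau_r})\supset H\supset\cl_{r+1}(H)$ would have at least
$(1-\eps)n^2$ elements, and $E_{\tau_r}$ would span. Also, $E_D$ has $D$
elements and does not span, so it carries a nonzero stress. The support of
this stress lies in $W$, so $|W|\ge cD/2$. By~\eqref{eq:W} and Markov's
inequality,
$$
\PP(E_{\tau_r}\text{ does not span})\le\frac{2\eps}{c\kappa^2}+o(1).
$$
Since $\eps$ is arbitrarily small, the theorem follows.
\end{proof}

For uniqueness we need two facts whose counterparts in rigidity theory are
known. The first is due to Connelly~\cite{Connelly}; see~\cite{SC,KTT} for
matrices. For arguments like the second see~\cite{CMNT,HT}. We include the
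short proofs.

\begin{lemma}\label{lem:stress}
Let $M$ be generic and let $M'$ be a completion of $M$ from $E$.
\begin{enumerate}
\item[(a)] Every $\omega\in\Omega(E)$ satisfies $M'^T\omega=0$ and
$\omega M'^T=0$.
\item[(b)] If $E$ spans in rank $r+1$, then $M'=M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal W$ be the Zariski closure of the image of
$(U,V)\mapsto UV^T|_E$. For generic $M$, its tangent space at $M|_E$ is
$T|_E$. Write $M'=U'V'^T$ with $n\times r$ factors. The differential at
$(U',V')$ maps into this same tangent space. So $\omega$ annihilates all
matrices $XV'^T+U'Y^T$, that is, $U'^T\omega=0$ and $\omega V'=0$.

(b) Let $x$ be a column of $M'$, and let $u,v\in\C^n$ be generic. By (a), every
stress on $E$ annihilates $xv^T$. So some $F\in T$ agrees with $xv^T$ on $E$.
The matrix $xv^T-F$ is tangent to the matrices of rank $r+1$ at $M+uv^T$ and
vanishes on $E$, so it is zero. Thus $(Px)(Qv)^T=0$, and $Px=0$. It follows
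that $P(M'-M)=0$, so $M'-M\in\N_r(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Part (a) is trivial for $r=n-1$. Otherwise it follows from
Theorem~\ref{thm:finite} in rank $r+1$ and Lemma~\ref{lem:stress}(b).

Put $t=\lceil\log n\rceil$ in (b) and $t=1$ in (c). It suffices to treat
$m=D+t<n^2$, so $k\to\infty$. Pass to a subsequence along which $k/n\to\kappa$
and $t/k^2$ converges. Fix $M$ generic for all patterns at once. For each
fixed $\eps>0$, w.h.p.
\begin{equation}\label{eq:star}
\text{every admissible $H$ with $|H|\ge D+\eps k^2$ spans in rank $r+1$.}
\end{equation}
For $\kappa>0$ this follows from Theorem~\ref{thm:gap} and
Lemma~\ref{lem:finish}(b). For $\kappa=0$, such an $H$ misses at most
$(k-1)^2$ positions, and w.h.p.\ at most $k/5+2\le(k-1)/4$ in each line, so
Lemma~\ref{lem:two}(a) applies. If $t/k^2$ has a positive limit,
then~\eqref{eq:star} and Lemma~\ref{lem:stress}(b) finish the proof. So assume
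$t=o(k^2)$, and take $\eps=e^{-5}/2$.

\emph{Step 1: w.h.p.\ $E_{m+1}\setminus\{e,f\}$ spans in rank $r$ for all
$e,f\in E_D$.} In case (c) this follows from Lemma~\ref{lem:two}(a). Indeed,
w.h.p.\ $E_D$ misses at most $k/4-2$ positions in each line, by the estimate
above if $\kappa=0$ and by Chernoff's bound if $0<\kappa\le1/5$.

In case (b), condition on a set $E_D$ that spans and
satisfies~\eqref{eq:star}. Fix $e,f\in E_D$, so that
$\dim\N_r(E_D\setminus\{e,f\})\le2$, and add $e_{D+1},\dots,e_{D+t}$ in turn.
While the current set does not span, its closure has fewer than $D+\eps k^2$
elements by~\eqref{eq:star}. The next position then fails to raise the rank
with probability at most $2\eps$. So the final set fails to span with
probability at most $t(2\eps)^{t-1}=O(n^{-5}\log n)$. There are at most $n^4$
pairs $e,f$.

\emph{Step 2: the largest rank of a stress rarely increases.} Let $\rho(E)$ be
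the largest rank of a matrix in $\Omega(E)$. Call $e\in E_{m+1}$
\emph{critical} if $\rho(E_{m+1}\setminus\{e\})<\rho(E_{m+1})$. Choose a minor
of order $\rho(E_{m+1})$ that is not identically zero on $\Omega(E_{m+1})$. It
is a polynomial of degree at most $n$ on this space, and it is divisible by
the linear form $\omega\mapsto\omega_e$ for every critical $e$.

On the event of Step 1, for distinct $e,f\in E_D$ there is a stress with
$\omega_e\neq0$ and $\omega_f=0$. So the forms indexed by $E_D$ are pairwise
non-proportional. Hence w.h.p.\ $E_{m+1}$ has at most $n+t+1$ critical
elements. Given the set $E_{m+1}$, its last element is uniform in it. Since
$m\ge rn$,
\begin{equation}\label{eq:jump}
\PP\big(\rho(E_{m+1})>\rho(E_m)\big)\le\frac{n+t+1}{m+1}+o(1)=o(1).
\end{equation}

\emph{Step 3: a second completion makes an increase likely.} Condition on
$e_1,\dots,e_m$. Suppose that $E_m$ spans, that~\eqref{eq:star} holds, and
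that $M$ has a completion $M'\neq M$ from $E_m$. Put $Z=M'-M$. By
Lemma~\ref{lem:stress}(b), the set of zeros of $Z$ does not span in rank
$r+1$. By~\eqref{eq:star} it has fewer than $D+\eps k^2$ elements. So with
conditional probability at least $1/2$, the position $e=e_{m+1}$ has
$Z_e\neq0$.

Suppose it does, and take $\omega\in\Omega(E_m)$ of rank $\rho(E_m)$. By
Lemma~\ref{lem:stress}(a), the columns of $Z$ lie in $\ker\omega^T$ and its
rows lie in $\ker\omega$. Since $E_m$ spans, some $\omega'\in\Omega(E_{m+1})$
has $\omega'_e\neq0$, and then
$$
\langle\omega',Z\rangle=\omega'_eZ_e\neq0 .
$$
Therefore $x^T\omega'y\neq0$ for some $x\in\ker\omega^T$ and
$y\in\ker\omega$. In bases that include $x$ and $y$, border an invertible
block of $\omega$ of order $\rho(E_m)$ by these two vectors. The resulting
minor of $\omega+s\omega'$ has a nonzero linear term in $s$. Thus
$\rho(E_{m+1})>\rho(E_m)$.

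The probability of a second completion is consequently at most twice the
probability in~\eqref{eq:jump}, plus $o(1)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

For $r\ge20\log n$, the number of random entries that rank minimization needs
for a generic matrix lies between $2nr-r^2$ and
$2nr-r^2+\lceil\log n\rceil$. The bound of~\cite{ENP} for Gaussian
measurements is $2nr-r^2+1$. The worst incoherent matrices need on the order
of $nr\log n$ entries~\cite{CT}, so that multiplicative logarithm is caused by
a null set of matrices.

Theorem~\ref{thm:finite} cannot be improved by even one entry. In
Theorem~\ref{thm:unique}(b) we expect that $\log n$ can be replaced by $1$,
but we have proved this only in the range of part (c). Because the proof uses
the regularity lemma, it gives no useful rate for the failure probability. It
also gives neither an efficient algorithm nor a bound on the effect of noise.

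Finally, the symmetry argument in the proof of Theorem~\ref{thm:finite} uses
only that stresses have large support and that closures cannot have
intermediate size. An analogue of Theorem~\ref{thm:gap} for symmetric matrices
could therefore lead to an exact form of the rigidity conjecture
of~\cite{KLM}. We do not prove such an analogue here.

\begin{thebibliography}{99}

\bibitem{BDGGZ} J.~Brakensiek, M.~Dhar, J.~Gao, S.~Gopi, and M.~Larson.
Rigidity matroids and linear algebraic matroids with applications to matrix
completion and tensor codes. Preprint, 2024.

\bibitem{CT} E.~J. Cand\`es and T.~Tao. The power of convex relaxation:
near-optimal matrix completion. \emph{IEEE Trans. Inform. Theory},
56:2053--2080, 2010.

\bibitem{Connelly} R.~Connelly. Generic global rigidity. \emph{Discrete
Comput. Geom.}, 33:549--563, 2005.

\bibitem{CMNT} J.~Cruickshank, F.~Mohammadi, A.~Nixon, and S.~Tanigawa.
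Identifiability of points and rigidity of hypergraphs under algebraic
constraints. Preprint, 2023.

\bibitem{ENP} Y.~C. Eldar, D.~Needell, and Y.~Plan. Unicity conditions for
low-rank matrix recovery. arXiv preprint, 2011.

\bibitem{Gross} D.~Gross. Recovering low-rank matrices from few coefficients
in any basis. \emph{IEEE Trans. Inform. Theory}, 57:1548--1566, 2011.

\bibitem{HT} H.~Hamaguchi and S.~Tanigawa. Sample complexity of low-rank
tensor recovery from uniformly random entries. Preprint, 2024.

\bibitem{Hariri} E.~Hariri. Optimal matrix completion. arXiv:2611.40571, 2026.

\bibitem{KTT} F.~J. Kir\'aly, L.~Theran, and R.~Tomioka. The algebraic
combinatorial approach for low-rank matrix completion. \emph{J. Mach. Learn.
Res.}, 16:1391--1436, 2015.

\bibitem{KS} J.~Koml\'os and M.~Simonovits. Szemer\'edi's regularity lemma and
its applications in graph theory. In \emph{Combinatorics, Paul Erd\H{o}s is
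Eighty}, vol.~2, pages 295--352, 1996.

\bibitem{KLM} M.~Krivelevich, A.~Lew, and P.~Michaeli. Rigid partitions: from
high connectivity to random graphs. Preprint, 2023.

\bibitem{KCP} S.~Kumar, R.~Calderbank, and H.~D. Pfister. Reed--Muller codes
achieve capacity on the quantum erasure channel. In \emph{Proc. IEEE ISIT},
2016.

\bibitem{LNPR} A.~Lew, E.~Nevo, Y.~Peled, and O.~E. Raz. Sharp threshold for
rigidity of random graphs. \emph{Bull. London Math. Soc.}, 55:490--501, 2023.

\bibitem{PP} Y.~Peled and N.~Peleg. On the rigidity of random graphs in
high-dimensional spaces. Preprint, 2024.

\bibitem{PBN} D.~L. Pimentel-Alarc\'on, N.~Boston, and R.~D. Nowak. A
characterization of deterministic sampling patterns for low-rank matrix
completion. \emph{IEEE J. Sel. Topics Signal Process.}, 10:623--636, 2016.

\bibitem{RBG} L.~R\'onyai, L.~Babai, and M.~K. Ganapathy. On the number of
zero-patterns of a sequence of polynomials. \emph{J. Amer. Math. Soc.},
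14:717--735, 2001.

\bibitem{SC} A.~Singer and M.~Cucuringu. Uniqueness of low-rank matrix
completion by rigidity theory. \emph{SIAM J. Matrix Anal. Appl.},
31:1621--1641, 2010.

\bibitem{Yan} H.~Yan, Y.~Cao, Y.~Tong, Q.~Zhang, C.~Lu, X.~Hu, and B.~Zhou.
Achieving order-optimal matrix completion via nuclear norm minimization.
arXiv:2612.05894, 2026.

\end{thebibliography}

\end{document}
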